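\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[A closed surface that bends along itself]{A smooth closed surface that bends along itself, and the Navier--Stokes equations in a curved thin domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $C^\infty$ embedded sphere in $\R^3$ which carries a nonzero Killing vector field but is not axially symmetric.
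The flow of this field slides the surface along itself, and it is a smooth isometric deformation of a closed surface that is not induced by Euclidean motions.
This answers a question of Miura which arose in the study of the thin-film limit of the Navier--Stokes equations.
We also show that his approximation theorem for stationary solutions fails on this surface, so its geometric hypothesis cannot be dropped.
The surface bifurcates from a surface of revolution.
To obtain it, we solve a Monge--Amp\`ere equation of mixed type with small divisors by the Nash--Moser theorem, keeping the rotation number of the asymptotic curves fixed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem settings and the outline of main results}
Let $\Gamma$ be a smooth closed surface in $\R^3$ with unit outward normal $n$.
For a tangential vector field $v$, let $D_\Gamma(v)$ be the symmetric part of its covariant derivative.
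The intrinsic and the extrinsic infinitesimal symmetries of $\Gamma$ form the spaces
\begin{align*}
\cK(\Gamma)&=\{v \mid v\cdot n=0,\ D_\Gamma(v)=0 \text{ on }\Gamma\},\\
\cR&=\{v(x)=b_1\times x+b_2 \mid b_1,b_2\in\R^3,\ v\cdot n=0\text{ on }\Gamma\}.
\end{align*}
One always has $\cR|_\Gamma\subset\cK(\Gamma)$, and $\cR\neq\{0\}$ exactly when $\Gamma$ is axially symmetric.

These spaces govern viscous flow in the thin domain
\[
\Omega_\varepsilon=\{y+sn(y)\mid y\in\Gamma,\ 0<s<\varepsilon\}.
\]
Consider the stationary Navier--Stokes equations with perfect slip,
\begin{equation}\label{E:Bulk}
\left\{\begin{aligned}
-\nu\Delta u^\varepsilon+(u^\varepsilon\cdot\nabla)u^\varepsilon+\nabla p^\varepsilon=f^\varepsilon,\quad \dv u^\varepsilon&=0 &&\text{in }\Omega_\varepsilon,\\
u^\varepsilon\cdot n_\varepsilon=0,\quad [D(u^\varepsilon)n_\varepsilon]_{\tan}&=0&&\text{on }\partial\Omega_\varepsilon,
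\end{aligned}\right.
\end{equation}
where $\nu>0$, $D(u)$ is the symmetric gradient and $n_\varepsilon$ is the normal of $\partial\Omega_\varepsilon$.
Their thin-film limit is
\begin{equation}\label{E:Lim}
-2\nu[\dv_\Gamma D_\Gamma(v)]_{\tan}+\overline{\nabla}_vv+\nabla_\Gamma p=f,\quad \dv_\Gamma v=0\quad\text{on }\Gamma,
\end{equation}
where $\overline{\nabla}$ is the covariant derivative.
The flows without dissipation are the elements of $\cR$ for \eqref{E:Bulk} and those of $\cK(\Gamma)$ for \eqref{E:Lim}.
In this setting, Miura's approximation theorems \cite{Miu20,Miu23} assume that
\begin{equation}\label{E:Q}
\cR|_\Gamma=\cK(\Gamma).
\end{equation}
The equality is known for convex surfaces, for axially symmetric ones, and for those of genus at least two.
Miura points out in \cite[Section 2]{Miu21} that it is unknown in general.

The question is a case of the classical rigidity problem for closed surfaces.
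A \emph{bending} of $\Gamma$ is a continuous family of isometric embeddings $\Gamma\to\R^3$ starting from the inclusion.
It is \emph{trivial} if each embedding is the restriction of a Euclidean motion (see \cite[Chapter 12]{Spi}).
The conjecture that a smooth closed surface has only trivial bendings is usually traced back to Euler; see \cite{Gho,Yau}.
A Killing field outside $\cR|_\Gamma$ generates a nontrivial bending, and we prove that such fields exist.

\begin{theorem}\label{T:Intro}
There is a closed surface $\Gamma$ of class $C^\infty$, embedded in $\R^3$ and diffeomorphic to the sphere, such that
\[
\dim\cK(\Gamma)=1,\qquad \cR=\{0\}.
\]
The flow of a nonzero $w\in\cK(\Gamma)$ is a smooth family of isometric embeddings $Y_t\colon\Gamma\to\R^3$, and for all small $t\neq0$ the map $Y_t$ is not the restriction of a Euclidean motion.
\end{theorem}

Hence \eqref{E:Q} is false in general, and so is the rigidity conjecture in the form stated above.
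Note that $Y_t(\Gamma)=\Gamma$.
The curvature of the surface at a material point changes in time, but the set which the surface occupies does not.
We do not decide whether a smooth closed surface admits a bending through mutually noncongruent subsets of $\R^3$.

On this surface the limit equations \eqref{E:Lim} have a steady flow without force which is not a rigid motion, while \eqref{E:Bulk} has none.
Moreover, forces of size $\varepsilon$ drive bulk flows of size one, and the main estimate of \cite{Miu23} fails (Theorem \ref{T:Thin}).

\subsection{Idea of the proof}
We look for an embedding without rotational symmetry of a rotationally symmetric metric on $S^2$.
We start from a surface of revolution with an infinitesimal bending, and bifurcate from it while adjusting the metric within the rotationally symmetric ones.
The unknown $u=|X|^2/2$ solves the Darboux equation.

The Gaussian curvature has to change sign.
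In our example it is negative in a thin band around the equator, so the linearized operator is elliptic on two caps, hyperbolic in the band, and of Tricomi type on two circles.
Its characteristics travel back and forth between these circles, and this produces small divisors.
Three observations let us deal with them.

First, we choose the profile so that, near the band, each Fourier mode of the linearized operator is a harmonic oscillator up to a small potential.
If the rotation number of the characteristics is badly approximable, then the operator has a bounded inverse in $L^2$ modulo a finite dimensional kernel.

Second, the characteristics of a nearby operator lift to a flow on a torus.
If the rotation number is unchanged, we can straighten this flow.
We then obtain coordinates, smooth up to both circles, in which the principal part on the band is a multiple of the unperturbed one.

Third, with a suitable weight the linearized Darboux operator is symmetric at every $u$, whether or not $u$ is a solution.
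Hence no first order term survives in the band.
What remains is a small potential and a small second order term supported in the caps, and both are handled by a Neumann series.

We use two parameters in the metric.
One keeps the rotation number fixed, and the other solves the bifurcation equation.

\subsection{Literature overview}
Closed convex surfaces are rigid by the theorem of Cohn-Vossen, and Alexandrov and Nirenberg \cite{Nir} extended rigidity to classes of tight surfaces; see \cite{HanHon,Spi}.
Without smoothness the conjecture fails, as shown by the Nash--Kuiper theory of $C^1$ embeddings \cite{Kui} and by Connelly's flexible polyhedra \cite{Con}.
Closed surfaces of revolution with infinitesimal bendings were found by Cohn-Vossen \cite{CV} and studied by Reshetnyak \cite{Res}, and our base surface is of this kind.
Bendings of a closed surface along itself were considered by Sabitov \cite{Sab}.
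To our knowledge, no nontrivial bending of a smooth closed surface was known.

The role of Killing fields in the uniform Korn inequality on thin domains was identified by Lewicka and M\"uller \cite{LewMul}.
Miura \cite{Miu20,Miu21,Miu22,Miu23} developed the corresponding theory of the Navier--Stokes equations.

Several of our tools are borrowed.
The symmetry of the linearized Darboux operator reflects a known variational structure, cf.\ \cite{Izm}.
The bifurcation scheme is that of Crandall and Rabinowitz \cite{CraRab}.
The straightening of torus flows is the theorem of Arnold and Moser \cite{Mos}, and the local normal form at a Tricomi line is due to Cibrario \cite{Cib}.
Reducing a linearized operator by changes of variables inside a Nash--Moser scheme follows Plotnikov and Toland \cite{PloTol}.
Badly approximable frequencies were used to obtain bounded inverses of wave operators by Bambusi \cite{Bam}, among others.

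\subsection{Organization of this paper}
Section \ref{S:Main} gives the notations and the precise results, and Section \ref{S:Tool} collects facts on tame maps and on the Darboux equation.
The base surface is built in Section \ref{S:Base}, and the linearized operator is inverted in Section \ref{S:Inv}.
We prove the main results in Section \ref{S:Pf}.
The normal form used in Section \ref{S:Inv} is established in Section \ref{S:NF}.

\section{Notations and main results}\label{S:Main}

\subsection{Functions on the sphere}
We use the height $z\in[-1,1]$ and the longitude $\theta$ as coordinates on $S^2$, so the area element is $dz\,d\theta$.
We write $(\cdot,\cdot)$ for the inner product of $L^2(S^2)$, $\|\cdot\|_s$ for the $H^s$-norm and $|\cdot|_s$ for the $C^s$-norm, where $s\geq0$ is an integer.
A function has \emph{mode} $m\geq0$ if it is of the form $\varphi_1(z)\cos m\theta+\varphi_2(z)\sin m\theta$.
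For an integer $k$, the spaces $C_k^\infty$ and $L_k^2$ consist of the functions invariant under $\theta\mapsto\theta+2\pi/k$.
We set $\T=\R/2\pi\mathbb{Z}$.

\subsection{Surfaces of revolution}
A \emph{profile} is an even positive function $r\in C^\infty(-1,1)$ which equals $\sqrt{1-z^2}$ near $z=\pm1$ and satisfies $r-zr'>0$.
We set
\begin{equation}\label{E:Prof}
\rho=r-zr',\qquad q=-r''/r,\qquad\text{so that}\quad \rho'=zqr.
\end{equation}
A profile defines a smooth embedding $X_r(z,\theta)=(r\cos\theta,r\sin\theta,z)$ of $S^2$.
We denote the induced metric by $g_r$ and put $u_r=|X_r|^2/2$.

\subsection{Main results}
Theorem \ref{T:Intro} follows from a bifurcation result.

\begin{theorem}\label{T:Bif}
There is a smooth family of $C^\infty$ embeddings $X^a\colon S^2\to\R^3$, $|a|<a_0$, with the following properties.
\begin{itemize}
\item[(i)] $X^0=X_r$ for a profile $r$, and the Gaussian curvature of $X^a$ changes sign.
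\item[(ii)] The metric induced by $X^a$ is invariant under all rotations $\theta\mapsto\theta+t$.
\item[(iii)] If $a\neq0$, there are no $b_1,b_2\in\R^3$ such that $\partial_\theta X^a=b_1\times X^a+b_2$.
\end{itemize}
\end{theorem}

For a field $u$ on $\Omega_\varepsilon$, let $M_\tau u$ be the tangential part of $\varepsilon^{-1}\int_0^\varepsilon u(y+sn(y))\,ds$.
For a field $w$ on $\Gamma$, let $\bar w(y+sn(y))=w(y)$.

\begin{theorem}\label{T:Thin}
Let $\Gamma$ and $w$ be as in Theorem \ref{T:Intro}, and let $\varepsilon>0$ be small.
\begin{itemize}
\item[(i)] The field $w$ solves \eqref{E:Lim} with $f=0$, while the only weak solution of \eqref{E:Bulk} with $f^\varepsilon=0$ is zero.
\item[(ii)] There are smooth $u^\varepsilon,p^\varepsilon,f^\varepsilon$ satisfying \eqref{E:Bulk} such that
\[
|f^\varepsilon|+|D(u^\varepsilon)|+|u^\varepsilon-\bar w|\leq c\varepsilon\quad\text{in }\Omega_\varepsilon,
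\]
with $c$ independent of $\varepsilon$.
\end{itemize}
\end{theorem}

\begin{remark}
Let $\mathbb{P}_\varepsilon$ be the Helmholtz projection.
The forces in (ii) satisfy $\|\mathbb{P}_\varepsilon f^\varepsilon\|_{L^2(\Omega_\varepsilon)}^2\leq c\varepsilon^3$ and $\|M_\tau\mathbb{P}_\varepsilon f^\varepsilon\|_{L^2(\Gamma)}\leq c\varepsilon$, and $u^\varepsilon$ is orthogonal to $\cR=\{0\}$.
Thus all the hypotheses of \cite[Theorem 2.5]{Miu23} hold with $f=0$ and $v=0$, except for the equality \eqref{E:Q} contained in its condition (A3).
That theorem would give $M_\tau u^\varepsilon\to0$, whereas $M_\tau u^\varepsilon\to w\neq0$.
\end{remark}

\section{Fundamental tools}\label{S:Tool}

\subsection{Tame maps}
We follow Hamilton \cite{Ham}.
A continuous map $F$ between graded Fr\'echet spaces is \emph{tame} if, locally, $|F(u)|_s\leq c_s(1+|u|_{s+l})$ for all $s$ with a fixed $l$.
It is \emph{smooth tame} if it is smooth and all its derivatives are tame.
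Our spaces are spaces of smooth sections over compact manifolds, possibly with boundary, their tame direct summands, and products with $\R$.
They are tame spaces, and the gradings $|\cdot|_s$ and $\|\cdot\|_s$ are tamely equivalent.
Nonlinear differential operators, composition of maps, inversion of diffeomorphisms, and composites of smooth tame maps are smooth tame \cite[Part II]{Ham}.

\begin{theorem}[{\cite[II.3.1.1 and III.1.1.1]{Ham}}]\label{T:NM}
\leavevmode
\begin{itemize}
\item[(i)] If a smooth tame family of linear maps is invertible and the family of inverses is tame, then the family of inverses is smooth tame.
\item[(ii)] Let $F$ be a smooth tame map from an open subset of a tame space to a tame space. If $DF(u)$ is invertible for every $u$ and the family of inverses is smooth tame, then $F$ is locally invertible with smooth tame local inverses.
\end{itemize}
\end{theorem}

We also use the standard consequences of interpolation
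\begin{equation}\label{E:Int}
|f|_i|f|_j\leq c|f|_0|f|_{i+j},\qquad |f|_i\|\phi\|_j\leq c\bigl(|f|_0\|\phi\|_{i+j}+|f|_{i+j}\|\phi\|_0\bigr),
\end{equation}
and their versions with all indices of $f$ shifted by a fixed integer.

\subsection{The Darboux equation}
Let $g$ be a metric on $S^2$ with curvature $K$ and area element $J\,dz\,d\theta$.
In this subsection $\nabla$ and $\dv_g$ refer to $g$.
For a function $u$ with $2u>|\nabla u|^2$ we set
\[
h=(2u-|\nabla u|^2)^{1/2},\qquad S=I-\nabla^2u,\qquad C=(\operatorname{tr}S)I-S,
\]
and
\[
F(g,u)=J\,(h^{-3}\det S-Kh^{-1}).
\]
We have $CS=(\det S)I$, and the Ricci identity gives $\dv_g\nabla^2u=\nabla\Delta u+K\nabla u$.
Hence
\begin{equation}\label{E:Id}
h\nabla h=S\nabla u,\qquad hC\nabla h=(\det S)\nabla u,\qquad \dv_gC=K\nabla u.
\end{equation}
If $X$ is an isometric embedding with $X\cdot n>0$ and $u=|X|^2/2$, then $h=X\cdot n$, and $S/h$ is the shape operator $dn$.
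So $F(g,u)=0$.
The converse is classical as well.

\begin{lemma}\label{L:Dar}
If $F(g,u)=0$, there is an isometric immersion $X$ of $(S^2,g)$ into $\R^3$ with $|X|^2=2u$.
It depends smoothly on any parameters in $(g,u)$, once its frame at one point is prescribed smoothly.
\end{lemma}

\begin{proof}
We have $\det(S/h)=K$, and \eqref{E:Id} gives
\[
\dv_g(C/h)=(Kh^{-1}-h^{-3}\det S)\nabla u=0.
\]
These are the Gauss and Codazzi equations for $S/h$.
Since $S^2$ is simply connected, Bonnet's theorem gives an isometric immersion $X$ with $dn=dX\circ(S/h)$.
It is obtained by solving linear ordinary differential equations, so it depends smoothly on parameters.
By \eqref{E:Id}, the differential of $dX(\nabla u)+hn$ equals $dX$.
After a translation we thus have $X=dX(\nabla u)+hn$, and $|X|^2=2u$.
\end{proof}

\begin{lemma}\label{L:Lin}
For every $u$ with $2u>|\nabla u|^2$,
\begin{equation}\label{E:Lin}
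D_uF(g,u)\phi=-J\dv_g(h^{-3}C\nabla\phi)-J(3h^{-5}\det S-Kh^{-3})\phi.
\end{equation}
In particular, $D_uF(g,u)$ is symmetric in $L^2(S^2)$.
For a profile $r$, the operator $L_r=D_uF(g_r,u_r)$ is
\begin{equation}\label{E:Lr}
L_r\phi=-\partial_z(\rho^{-2}\partial_z\phi)-q\rho^{-2}\partial_\theta^2\phi-2qr\rho^{-3}\phi.
\end{equation}
\end{lemma}

\begin{proof}
The variation of $\det S$ is $-C:\nabla^2\phi$, and that of $h$ is $(\phi-\nabla u\cdot\nabla\phi)/h$.
Hence
\[
J^{-1}D_uF\,\phi=-h^{-3}C:\nabla^2\phi+(3h^{-5}\det S-Kh^{-3})(\nabla u\cdot\nabla\phi-\phi).
\]
By \eqref{E:Id}, $-\dv_g(h^{-3}C)=(3h^{-5}\det S-Kh^{-3})\nabla u$, which proves \eqref{E:Lin}.

For $X_r$, let $e=(1+r'^2)^{1/2}$.
Then $g_r=e^2dz^2+r^2d\theta^2$, $J=re$ and $h=\rho/e$.
The principal curvatures are $qr/e^3$ along meridians and $1/(re)$ along parallels.
Inserting these in \eqref{E:Lin} gives \eqref{E:Lr}.
\end{proof}

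Near the poles, $L_r=-\Delta_{S^2}-2$.
For a large constant $c_0$, the operator $L_r-c_0\partial_\theta^2$ is elliptic on all of $S^2$, and on functions of mode $m$ it equals $L_r+c_0m^2$.
So on each mode $L_r$ is self-adjoint and bounded below, with compact resolvent and smooth eigenfunctions.
For $m\geq1$ we have $(L_r\phi,\phi)=\pi Q_m(r;\varphi)$ when $\phi=\varphi(z)\cos m\theta$, where
\begin{equation}\label{E:Qm}
Q_m(r;\varphi)=\int_{-1}^1\rho^{-2}\Bigl\{\varphi'^2+q\Bigl(m^2-\frac{2r}{\rho}\Bigr)\varphi^2\Bigr\}\,dz.
\end{equation}

\section{The base surface}\label{S:Base}
Let $\omega=\sqrt2-1$.
Since $\omega$ is a quadratic irrational, there is $\gamma>0$ such that
\begin{equation}\label{E:Dio}
|j\omega-i|\geq\gamma/j\quad\text{for all integers }j\geq1\text{ and }i.
\end{equation}
For an integer $k\geq2$ we set $\delta=(\omega/k)^{1/2}$.

\subsection{A profile with an infinitesimal bending}

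\begin{lemma}\label{L:Prof}
For large $k$ there are $z_1\in(\delta,1/2)$ and a profile $r$ such that
\begin{itemize}
\item[(a)] $q=z^2-\delta^2$ for $|z|\leq z_1$, $q>0$ for $|z|>\delta$, and $r=\sqrt{1-z^2}$ for $|z|\geq1/2$;
\item[(b)] $|\rho(1/\rho)''-2qr/\rho|\leq\gamma k/2$ for $|z|\leq z_1$;
\item[(c)] $L_r$ annihilates a nonzero smooth function $\varphi(z)\cos k\theta$ with $\varphi$ even.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar q_0(y)=y^2-1$ and $\beta(y)=\frac54\omega^2(y-y^3/9)$.
Then $\beta(\pm3)=0$, and $\beta'-\beta^2+\omega^2\bar q_0\geq\omega^2/4$ on $[-3,3]$ because $\omega^2<1/5$.
Expanding $\int(\psi'+\beta\psi)^2\,dy\geq0$, we get
\begin{equation}\label{E:Pos}
\int_{-3}^3(\psi'^2+\omega^2\bar q_0\psi^2)\,dy\geq\frac{\omega^2}{4}\int_{-3}^3\psi^2\,dy,\qquad\psi\in H^1(-3,3).
\end{equation}
The left-hand side is therefore coercive on $H^1(-3,3)$.

Next take $Y>3$ and an even $\psi_1\in C_c^\infty(-Y,Y)$ with $\psi_1=1$ on $[-1,1]$ and $\int\psi_1'^2\,dy<\omega^2$.
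Since $\int_{-1}^1\bar q_0\,dy=-4/3$, there is an even smooth $\bar q_1$ which equals $\bar q_0$ on some $[-y_1,y_1]$ with $1<y_1<2$, is positive for $|y|>1$, and satisfies
\begin{equation}\label{E:Neg}
\int(\psi_1'^2+\omega^2\bar q_1\psi_1^2)\,dy<0.
\end{equation}
These choices do not depend on $k$.

For $i=0,1$, define $r_i$ on $|z|\leq Y\delta$ by
\[
r_i''=-\delta^2\bar q_i(z/\delta)r_i,\qquad r_i(0)=1,\qquad r_i'(0)=0.
\]
On this interval $r_i=1+O(\delta^4)$, $r_i'=O(\delta^3)$ and $\rho_i=1+O(\delta^4)$.
For small $\delta$, the chord from $(Y\delta,r_i(Y\delta))$ to $(1/2,\sqrt3/2)$ has slope close to $\sqrt3-2$.
This lies strictly between $r_i'(Y\delta)$ and the slope $-1/\sqrt3$ of the unit circle at $z=1/2$.
Hence $r_i$ extends to an even smooth function with $r_i''<0$ for $|z|>\delta$ which equals $\sqrt{1-z^2}$ for $|z|\geq1/2$.
By \eqref{E:Prof}, $\rho_i\geq\rho_i(\delta)\geq1/2$, and also $r_i\leq2$.

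Thus $r_\tau=(1-\tau)r_0+\tau r_1$, $\tau\in[0,1]$, is a profile satisfying (a) with $z_1=y_1\delta$.
It satisfies (b) for large $k$, since the function in (b) is $O(\delta^2)$.

Substitute $z=\delta y$ in \eqref{E:Qm} and use $k\delta^2=\omega$.
By \eqref{E:Pos}, the part of $Q_k(r_0;\cdot)$ over $|z|\leq3\delta$ is positive definite for large $k$.
On the rest we have $q(k^2-2r/\rho)>0$.
So $Q_k(r_0;\cdot)$ is positive definite, while $Q_k(r_1;\psi_1(\cdot/\delta))<0$ for large $k$ by \eqref{E:Neg}.
The lowest eigenvalue of $L_{r_\tau}$ on the functions $\varphi(z)\cos k\theta$ with $\varphi$ even is continuous in $\tau$.
It therefore vanishes for some $\tau$, which gives (c).
\end{proof}

From now on $k$, $\delta$, $z_1$ and $r$ are fixed, and constants may depend on them.
We write $L_0=L_r$, and we call $\Sigma=\{|z|\leq\delta\}$ the \emph{band}.

\subsection{Estimates for the unperturbed operator}
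Let $\cD$ be the domain of the closure of $L_0$ on $C_k^\infty$, with norm $\|\phi\|_\cD=\|L_0\phi\|_0+\|\phi\|_0$.
This closure is self-adjoint in $L^2_k$, being the direct sum of its restrictions to the modes.

\begin{lemma}\label{L:Cap}
Let $d=|z|-\delta$.
For $\phi\in\cD$,
\[
\bigl\|d^3(|\nabla\phi|+|\nabla^2\phi|)\bigr\|_{L^2(S^2\setminus\Sigma)}\leq c\|\phi\|_\cD.
\]
\end{lemma}

\begin{proof}
Away from $\Sigma$ this is the interior elliptic estimate.
Let $(z_0,\theta_0)\notin\Sigma$ have a small value $d_0$ of $d$.
On the box $|z-z_0|<d_0/2$, $|\theta-\theta_0|<d_0^{3/2}$, the function $q$ is comparable to $d_0$.
In the variables $(z-z_0)/d_0$ and $(\theta-\theta_0)/d_0^{3/2}$, the operator $d_0^2L_0$ is thus uniformly elliptic, with coefficients bounded in $C^1$.
The interior $H^2$ estimate bounds the $L^2$-norm of $d_0^3(|\nabla\phi|+|\nabla^2\phi|)$ on the half-sized box by those of $L_0\phi$ and $\phi$ on the full box.
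We sum the squares over a covering with bounded overlap.
\end{proof}

\begin{lemma}\label{L:Gap}
The kernel of $L_0$ in $\cD$ is finite dimensional and consists of smooth functions.
If $\Pi$ is the $L^2$-orthogonal projection onto it, then $L_0+\Pi\colon\cD\to L_k^2$ is an isomorphism.
\end{lemma}

\begin{proof}
Since $L_0$ has compact resolvent on each mode, it suffices to prove $\|\phi\|_0\leq c\|L_0\phi\|_0$ for smooth $\phi$ of mode $m=jk$, uniformly for large $j$.

Take $\vartheta\in C_c^\infty(-z_1,z_1)$ equal to one on $[-\delta',\delta']$ for some $\delta'>\delta$, and let $\Omega'=\{|z|>\delta'\}$.
By Lemma \ref{L:Cap},
\[
m\|\phi\|_{H^1(\Omega')}=\|\partial_\theta\phi\|_{H^1(\Omega')}\leq c\|\phi\|_\cD.
\]
Hence
\begin{equation}\label{E:Cut}
\|(1-\vartheta)\phi\|_0+\|[L_0,\vartheta]\phi\|_0\leq cm^{-1}\|\phi\|_\cD.
\end{equation}
For $\psi=\vartheta\phi/\rho$, formula \eqref{E:Lr} and Lemma \ref{L:Prof}(a) give
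\[
\rho L_0(\vartheta\phi)=-\partial_z^2\psi+m^2(z^2-\delta^2)\psi+\{\rho(1/\rho)''-2qr/\rho\}\psi.
\]
The eigenvalues of $-\partial_z^2+m^2(z^2-\delta^2)$ in $L^2(\R)$ are
\[
m(2i+1)-m^2\delta^2=jk(2i+1-j\omega),\qquad i\geq0.
\]
By \eqref{E:Dio} they have modulus at least $\gamma k$.
With Lemma \ref{L:Prof}(b) we obtain $\|\vartheta\phi\|_0\leq c\|L_0(\vartheta\phi)\|_0$.
By \eqref{E:Cut}, it follows that $\|\phi\|_0\leq c\|L_0\phi\|_0+cm^{-1}\|\phi\|_0$, and the last term is absorbed for large $m$.
\end{proof}

\subsection{The kernel and the parameters}
By Lemmas \ref{L:Prof}(c) and \ref{L:Gap}, there is a largest positive multiple $m_*$ of $k$ such that $L_0$ annihilates a nonzero smooth function
\[
\phi_0=\varphi_0(z)\cos m_*\theta,\qquad\varphi_0\text{ even}.
\]
We normalize $\|\phi_0\|_0=1$.
Let $G$ be the group generated by $\theta\mapsto\theta+2\pi/m_*$, $\theta\mapsto-\theta$ and $z\mapsto-z$.
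Let $C_G^\infty\subset C_k^\infty$ be the space of smooth $G$-invariant functions.

\begin{lemma}\label{L:Ker}
The kernel of $L_0$ in $C_G^\infty$ is spanned by $\phi_0$.
Moreover, there is an even smooth function $\dot r$ with compact support in $\{1/2<|z|<1\}$ such that
\begin{equation}\label{E:Tr}
\frac{d}{d\tau}\Big|_{\tau=0}(L_{r+\tau\dot r}\phi_0,\phi_0)\neq0.
\end{equation}
\end{lemma}

\begin{proof}
Each mode of an element of the kernel has the form $\varphi(z)\cos jm_*\theta$ with $\varphi$ even, and lies in the kernel.
The modes with $j\geq2$ vanish by the choice of $m_*$.
For $j=1$, an even solution of the ordinary differential equation is determined by $\varphi(0)$.
For $j=0$, the function $z$ is a solution by \eqref{E:Prof}.
So $\rho^{-2}(z\varphi'-\varphi)$ is constant, and the constant is zero because $\rho^{-2}=1-z^2$ near the poles.
Thus $\varphi$ is an even multiple of $z$, that is, $\varphi=0$.

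Now write $m=m_*$ and $\varphi=\varphi_0$.
The integrand of \eqref{E:Qm} is $\rho^{-2}\varphi'^2-r''T_1$, and its partial derivative with respect to $\rho$ is $T_2$, where
\[
T_1=(m^2r^{-1}\rho^{-2}-2\rho^{-3})\varphi^2,\qquad T_2=-2\rho^{-3}\varphi'^2+r''(2m^2r^{-1}\rho^{-3}-6\rho^{-4})\varphi^2.
\]
The variation of $\rho$ is $\dot r-z\dot r'$.
So the left-hand side of \eqref{E:Tr} is $\pi\int E\dot r\,dz$, with the even function
\[
E=-T_1''+2T_2+zT_2'+m^2r''r^{-2}\rho^{-2}\varphi^2.
\]
For $z>1/2$ we have $\rho=1/r$, $r''=-r^{-3}$ and $d/dz=-(z/r)\,d/dr$.
There $\varphi$ is a nonzero bounded solution of the Legendre equation of degree one and order $m$.
Up to a nonzero factor it is therefore $r^m(1+O(r^2))$, a convergent series in $r$.
As $z\to1$ we find $T_1\sim m^2r^{2m+1}$ and $T_2\sim-4m^2r^{2m-1}$, and
\[
E\sim m^2\{-(4m^2-1)+4(2m-1)-1\}r^{2m-3}=-4m^2(m-1)^2r^{2m-3}.
\]
Since $m\geq2$, $E$ does not vanish near $z=1$, and $\dot r$ exists.
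\end{proof}

Let $\tilde r_{\mu_1}$ solve $\tilde r''=-(z^2-\delta^2-\mu_1)\tilde r$ with $\tilde r(0)=1$ and $\tilde r'(0)=0$.
Then $\tilde r_0=r$ for $|z|\leq z_1$.
Fix an even $\vartheta\in C_c^\infty(-z_1,z_1)$ equal to one near $[-\delta,\delta]$.
For small $\mu=(\mu_1,\mu_2)\in\R^2$ we define the profile
\begin{equation}\label{E:Fam}
r_\mu=r+\vartheta(\tilde r_{\mu_1}-\tilde r_0)+\mu_2\dot r.
\end{equation}
On a fixed neighborhood of $\Sigma$ it has $q=z^2-\delta^2-\mu_1$.

\section{Inversion of the linearized operator}\label{S:Inv}
In this section $\dv$ refers to the measure $dz\,d\theta$.
We consider operators
\[
L\phi=-\dv(A\,d\phi)+V\phi,
\]
where $A$ is a smooth symmetric contravariant $2$-tensor field and $V$ is a smooth function.
All objects are invariant under $\theta\mapsto\theta+2\pi/k$, and all diffeomorphisms commute with this rotation.
The operators \eqref{E:Lin} have this form when $g$ and $u$ are invariant.
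The coefficients of $L_0$ are
\[
A_0=\rho^{-2}(\partial_z\otimes\partial_z+q\,\partial_\theta\otimes\partial_\theta),\qquad V_0=-2qr\rho^{-3}.
\]
For a diffeomorphism $\Phi$, we let $\Phi^*A$ be the pullback of $A$ as a tensor density, so that
\[
\int\Phi^*A\bigl(d(\phi\circ\Phi),d(\phi\circ\Phi)\bigr)=\int A(d\phi,d\phi).
\]

We call a quantity $Z$ depending on $(A,V)$ \emph{controlled} if, for some $l$ and all $s$,
\[
|Z-Z_0|_s\leq c_s|(A-A_0,V-V_0)|_{s+l}
\]
whenever $Z$ is defined and $(A,V)$ lies in a fixed neighborhood of $(A_0,V_0)$.
Here $Z_0$ is the value at $(A_0,V_0)$.
A smooth tame function of $(A,V)$ is controlled, as one sees by integrating its derivative along a segment.
For the same reason, so is a smooth tame function of controlled quantities.

\subsection{Normal form on the band}

\begin{lemma}\label{L:NF}
There is a real-valued smooth tame function $\lambda$ on a neighborhood of $A_0$ with the following properties.
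\begin{itemize}
\item[(i)] If $A$ is the coefficient of $L_{r_\mu}$, then $\lambda(A)=-k\mu_1/2$.
\item[(ii)] If $\lambda(A)=0$, there are a diffeomorphism $\Phi$ of $S^2$, a smooth function $\sigma>0$ and a smooth tensor field $B$ such that
\[
\Phi^*A=\sigma^2(A_0+B),\qquad B=0\ \text{ on }\Sigma.
\]
They are controlled, and $(\Phi,\sigma,B)=(\mathrm{id},1,0)$ for $A=A_0$.
\end{itemize}
\end{lemma}

The proof is given in Section \ref{S:NF}.

\subsection{Tame estimates}
We first treat the perturbations that remain after the normal form.

\begin{lemma}\label{L:Pert}
Let
\[
\cE\phi=-\dv(B\,d\phi)+W\phi+\int_{S^2}\kappa(\cdot,y)\phi(y)\,dy,
\]
where $B$, $W$, $\kappa$ are smooth and $B=0$ on $\Sigma$.
Put $N_s=|(B,W,\kappa)|_{s+4}$.
If $N_2$ is small enough, then $T=L_0+\Pi+\cE$ is a bijection of $C_k^\infty$, and
\[
\|T^{-1}f\|_s\leq c_s(\|f\|_s+N_s\|f\|_2)\quad\text{for all }s\geq2.
\]
\end{lemma}

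\begin{proof}
Since $B$ vanishes on $\Sigma$, Taylor's formula gives $|B|+|\nabla B|\leq cN_0d^3$ outside $\Sigma$.
By Lemma \ref{L:Cap},
\begin{equation}\label{E:Rel}
\|\cE\phi\|_0\leq cN_0\|\phi\|_\cD.
\end{equation}
By Lemma \ref{L:Gap} and a Neumann series, $T\colon\cD\to L_k^2$ is an isomorphism whose inverse is uniformly bounded.

Let $f\in C_k^\infty$ and $\phi=T^{-1}f$.
The rotations $R_t\colon\theta\mapsto\theta+t$ act isometrically on $\cD$ and $L^2_k$, commute with $L_0+\Pi$, and preserve $\Sigma$.
By \eqref{E:Rel}, the map $t\mapsto R_t\cE R_{-t}$ is smooth in the norm of operators from $\cD$ to $L_k^2$.
Its $j$-th derivative $\cE_j$ at $t=0$ has norm at most $c_jN_j$.
Therefore $R_t\phi=(R_tTR_{-t})^{-1}R_tf$ is smooth in $t$ with values in $\cD$, and
\[
T\partial_\theta^s\phi=\partial_\theta^sf-\sum_{j=1}^s\binom{s}{j}\cE_j\partial_\theta^{s-j}\phi.
\]
Induction on $s$ and \eqref{E:Int} yield
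\begin{equation}\label{E:Th}
\|\partial_\theta^s\phi\|_\cD\leq c_s(\|f\|_s+N_s\|f\|_0).
\end{equation}

The other derivatives come from the operator $T'=T-c_0\partial_\theta^2$, whose differential part is uniformly elliptic on $S^2$.
We have $T'\phi=f-c_0\partial_\theta^2\phi$.
By \eqref{E:Th}, $\phi\in H^2$ and $\|\phi\|_2\leq c\|f\|_2$.
Expansion in spherical harmonics and Young's inequality give, for $s\geq2$ and $\eta>0$,
\[
\|\partial_\theta^2\phi\|_{s-1}\leq c_s(\|\phi\|_s+\|\partial_\theta^{2s}\phi\|_0),\qquad
\|\partial_\theta^2\phi\|_{s-2}\leq\eta\|\phi\|_s+c_{s,\eta}\|\partial_\theta^s\phi\|_0.
\]
By the first inequality and elliptic regularity, $\phi\in H^s$ implies $\phi\in H^{s+1}$.
So $\phi$ is smooth.
Differentiating the equation and using \eqref{E:Int}, we have the usual tame elliptic estimate
\[
\|\phi\|_s\leq c_s\bigl(\|T'\phi\|_{s-2}+(1+N_s)\|\phi\|_2\bigr).
\]
The second inequality with small $\eta$ and \eqref{E:Th} complete the proof.
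\end{proof}

\begin{proposition}\label{P:Inv}
If $(A,V)$ is close to $(A_0,V_0)$ and $\lambda(A)=0$, then $L+\Pi$ is a bijection of $C_k^\infty$.
Moreover, for some $l$ and all $s$,
\begin{equation}\label{E:Tame}
\|(L+\Pi)^{-1}f\|_s\leq c_s\bigl(\|f\|_{s+l}+|(A,V)|_{s+l}\|f\|_l\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Take $\Phi$, $\sigma$, $B$ from Lemma \ref{L:NF} and let $U\psi=(\psi/\sigma)\circ\Phi^{-1}$.
If $J_\Phi$ is the Jacobian of $\Phi$, the adjoint is $U^*f=\sigma^{-1}J_\Phi\,(f\circ\Phi)$.
With $\tilde A=A_0+B$ and $\ell=\log\sigma$,
\[
(LU\psi,U\psi)=\int\tilde A(d\psi-\psi\,d\ell,\,d\psi-\psi\,d\ell)+\sigma^{-2}J_\Phi(V\circ\Phi)\psi^2.
\]
The cross term is $-\tilde A(d(\psi^2),d\ell)$, and we integrate it by parts.
Since $U^*LU$ is symmetric, it is determined by its quadratic form.
Hence
\[
U^*LU\psi=L_0\psi-\dv(B\,d\psi)+W\psi,
\]
where
\[
W=\dv(\tilde A\,d\ell)+\tilde A(d\ell,d\ell)+\sigma^{-2}J_\Phi(V\circ\Phi)-V_0.
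\]
If $\{e_i\}$ is an orthonormal basis of the range of $\Pi$, then $U^*\Pi U-\Pi$ has the kernel
\[
\kappa=\sum_i(U^*e_i\otimes U^*e_i-e_i\otimes e_i).
\]
The quantities $B$, $W$, $\kappa$ are controlled and vanish at $(A_0,V_0)$.
So Lemma \ref{L:Pert} applies to $T=U^*(L+\Pi)U$.
The estimate \eqref{E:Tame} follows from $(L+\Pi)^{-1}=UT^{-1}U^*$, the tame estimates for products and compositions, and \eqref{E:Int}.
\end{proof}

\section{Proofs of the main results}\label{S:Pf}

\subsection{Bifurcation}

\begin{proof}[Proof of Theorem \ref{T:Bif}]
For small $\mu\in\R^2$ and $\upsilon\in C_G^\infty$, let
\[
\mathcal{F}(\mu,\upsilon)=F(g_{r_\mu},u_{r_\mu}+\upsilon),\qquad L(\mu,\upsilon)=D_\upsilon\mathcal{F}(\mu,\upsilon).
\]
Then $\mathcal{F}$ takes values in $C_G^\infty$, $\mathcal{F}(\mu,0)=0$, and $L(\mu,0)=L_{r_\mu}$.

\emph{Step 1: fixing the rotation number.}
Let $A(\mu,\upsilon)$ be the principal coefficient of $L(\mu,\upsilon)$, and let $\Lambda(\mu,\upsilon)=\lambda(A(\mu,\upsilon))$.
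This is a smooth tame function, and $\Lambda(\mu,0)=-k\mu_1/2$ by Lemma \ref{L:NF}(i).
Thus $\partial_{\mu_1}\Lambda\neq0$ near the origin, and Theorem \ref{T:NM}(ii) applies to $(\mu_1,\mu_2,\upsilon)\mapsto(\Lambda,\mu_2,\upsilon)$.
We obtain a smooth tame function $M$ with
\begin{equation}\label{E:M}
\Lambda(M(\mu_2,\upsilon),\mu_2,\upsilon)=0,\qquad M(\mu_2,0)=0.
\end{equation}

\emph{Step 2: the equation.}
The group $G$ commutes with $L_0$ and hence with $\Pi$.
By Lemma \ref{L:Ker}, $\Pi\psi=(\psi,\phi_0)\phi_0$ for $\psi\in C_G^\infty$.
For small $(a,\psi)\in\R\times C_G^\infty$ we set
\[
v=\phi_0+\psi-\Pi\psi,\qquad\mu_2=(\psi,\phi_0),\qquad\mu_1=M(\mu_2,av),
\]
and
\[
\cG(a,\psi)=\cG_0(a,\mu,v),\qquad\text{where}\quad\cG_0(a,\mu,v)=\int_0^1L(\mu,\tau av)v\,d\tau.
\]
The map $\cG$ is smooth tame, and $\cG(0,0)=L_0\phi_0=0$.
Also $a\cG_0=\mathcal{F}(\mu,av)$.
This gives $D_v\cG_0=L(\mu,av)$ for $a\neq0$, and by continuity for $a=0$.
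Writing $L=L(\mu,av)$, we obtain
\begin{equation}\label{E:DG}
D_\psi\cG\,\dot\psi=(L+\Pi)\dot\psi+\ell_1(\dot\psi)w_1+\ell_2(\dot\psi)w_2,
\end{equation}
where
\[
\ell_1=D_\psi\mu_1,\quad w_1=\partial_{\mu_1}\cG_0,\qquad\ell_2=(\cdot,\phi_0),\quad w_2=\partial_{\mu_2}\cG_0-(L+1)\phi_0.
\]

\emph{Step 3: the inverse of the derivative.}
By \eqref{E:M}, Proposition \ref{P:Inv} applies to $L$ for all small $(a,\psi)$.
Since $L+\Pi$ commutes with $G$, its inverse $R$ preserves $C_G^\infty$.
The family $R$ satisfies a tame estimate by \eqref{E:Tame}.
It is continuous, by \eqref{E:Tame} and the identity $R-R'=R(L'-L)R'$ for two parameter values.
So it is smooth tame by Theorem \ref{T:NM}(i).

The operator \eqref{E:DG} is bijective if and only if it is injective, and this holds if and only if the $2\times2$ matrix $H=(\delta_{ij}+\ell_i(Rw_j))$ is invertible.
In that case its inverse is
\[
f\mapsto Rf-\sum_{i,j}(H^{-1})_{ij}\,\ell_j(Rf)\,Rw_i.
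\]
At $(a,\psi)=(0,0)$ we have $\ell_1=0$ by \eqref{E:M}, and
\[
D_\psi\cG\,\dot\psi=L_0\dot\psi+(\dot\psi,\phi_0)\,\partial_{\mu_2}L_{r_\mu}\big|_{\mu=0}\phi_0.
\]
Suppose that this vanishes.
Taking the inner product with $\phi_0$ and using \eqref{E:Tr}, we get $(\dot\psi,\phi_0)=0$.
Then $L_0\dot\psi=0$, and $\dot\psi=0$ by Lemma \ref{L:Ker}.
Hence $H$ is invertible at the origin and, by continuity, near it.
So $D_\psi\cG$ has a smooth tame family of inverses near the origin.

\emph{Step 4: conclusion.}
We apply Theorem \ref{T:NM}(ii) to $(a,\psi)\mapsto(a,\cG(a,\psi))$.
It gives a smooth curve $\psi(a)$ with $\psi(0)=0$ and $\cG(a,\psi(a))=0$.
Let $\mu(a)$ and $v_a$ be the corresponding values of $\mu$ and $v$.
Then $\mu(0)=0$, $v_0=\phi_0$, and
\[
F(g_{r_{\mu(a)}},u^a)=0,\qquad u^a=u_{r_{\mu(a)}}+av_a.
\]
Lemma \ref{L:Dar} gives a smooth family of immersions $X^a$ with $X^0=X_r$, induced metric $g_{r_{\mu(a)}}$, and $|X^a|^2=2u^a$.
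For small $a$ they are embeddings, and (i) and (ii) hold.

At $a=0$, the function $\partial_\theta v_a$ and the three components of $X^a$ are linearly independent, since the former has mode $m_*\geq2$ and the latter have modes $0$ and $1$.
They remain independent for small $a$.
If $\partial_\theta X^a=b_1\times X^a+b_2$, then
\[
a\,\partial_\theta v_a=\partial_\theta u^a=X^a\cdot\partial_\theta X^a=b_2\cdot X^a,
\]
which forces $a=0$.
This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Intro}]
Let $\Gamma=X^a(S^2)$ with $a\neq0$, and let $w$ be the push-forward of $\partial_\theta$.
By Theorem \ref{T:Bif}, $w\in\cK(\Gamma)\setminus\cR|_\Gamma$.

Killing fields annihilate $K$, and $K$ is not constant.
On a disc where $dK\neq0$ and $w\neq0$, any Killing field is thus of the form $\chi w$.
The symmetric part of $\nabla_\Gamma\chi\otimes w$ then vanishes, so $\chi$ is constant.
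Since a Killing field is determined by its restriction to an open set, $\cK(\Gamma)=\R w$.
It follows that $\cR|_\Gamma=\{0\}$, and $\cR=\{0\}$ because $\Gamma$ is not contained in a plane.

The times $t$ for which $Y_t$ is the restriction of a Euclidean motion form a closed subgroup of $\R$.
If this subgroup were $\R$, the motions would be unique and smooth in $t$, and differentiation would give $w\in\cR|_\Gamma$.
So it is discrete.
\end{proof}

\subsection{Flows in the thin domain}

\begin{proof}[Proof of Theorem \ref{T:Thin}]
Since $D_\Gamma(w)=0$, we have $\dv_\Gamma w=0$ and $\overline{\nabla}_ww=-\nabla_\Gamma|w|^2/2$.
So $w$ solves \eqref{E:Lim} with $f=0$.
If $u$ is a weak solution of \eqref{E:Bulk} with $f^\varepsilon=0$, testing with $u$ gives $D(u)=0$.
Then $u$ is a rigid motion tangent to $\Gamma\subset\partial\Omega_\varepsilon$, so $u\in\cR=\{0\}$.
This proves (i).

For (ii) we use the coordinates $(y,s)\in\Gamma\times[0,\varepsilon]$.
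The Euclidean metric is $g_s+ds^2$, and the volume element is $\mathcal{J}(y,s)\,dy\,ds$, where $g_s$ and $\mathcal{J}$ are smooth and $\mathcal{J}(y,0)=1$.
Let
\[
j(y,s)=\varepsilon\,\frac{\int_0^s\mathcal{J}(y,s')\,ds'}{\int_0^\varepsilon\mathcal{J}(y,s')\,ds'},\qquad
Z(y)=\frac{\partial_sj}{\mathcal{J}}\,w,\qquad\beta=-\frac{w\cdot\nabla_\Gamma j}{\mathcal{J}}.
\]
Note that $Z$ does not depend on $s$.
We set $u^\varepsilon=Z+\beta\partial_s$ in these coordinates.
Then
\[
\mathcal{J}\dv u^\varepsilon=\dv_\Gamma(\mathcal{J}Z)+\partial_s(\mathcal{J}\beta)=0,
\]
and $\beta=0$ at $s=0$ and $s=\varepsilon$.
The tangential, mixed and normal blocks of $2D(u^\varepsilon)$ are
\[
\mathcal{L}_Zg_s+\beta\partial_sg_s,\qquad d_y\beta,\qquad2\partial_s\beta,
\]
where $\mathcal{L}$ is the Lie derivative.
The mixed block vanishes on the boundary, so the boundary conditions in \eqref{E:Bulk} hold.

We have $j=s+O(\varepsilon^2)$ and $\partial_sj=1+O(\varepsilon)$.
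Hence $Z=w+O(\varepsilon)$, $\beta=O(\varepsilon^2)$ and $\partial_s\beta=O(\varepsilon)$, and all these bounds persist under $y$-derivatives.
Since $\mathcal{L}_wg_0=0$, the tensor $D(u^\varepsilon)$ and its $y$-derivatives are $O(\varepsilon)$.
The $s$-derivative of the mixed block is also $O(\varepsilon)$, so
\[
\dv D(u^\varepsilon)=\nabla\partial_s\beta+O(\varepsilon).
\]
With $p^\varepsilon=|u^\varepsilon|^2/2+2\nu\partial_s\beta$, the force in \eqref{E:Bulk} is
\[
f^\varepsilon=2D(u^\varepsilon)u^\varepsilon-2\nu\{\dv D(u^\varepsilon)-\nabla\partial_s\beta\}=O(\varepsilon).\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{L:NF}}\label{S:NF}
Near the band we use the coordinates $x=k\theta\in\T$ and $y=z/\delta$, so that $\Sigma=\T\times[-1,1]$.
As a quadratic form in the covector $(\xi_x,\xi_y)$, the tensor $A_0$ is a positive multiple of $\xi_y^2-\omega^2(1-y^2)\xi_x^2$.

\emph{Step 1: the parabolic curves.}
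For $A$ near $A_0$, the function $\det A$ vanishes near $y=\pm1$ exactly on graphs $y=y_\pm(x)$.
They are smooth tame in $A$, by Theorem \ref{T:NM}(ii) applied to $(A,y(\cdot))\mapsto(A,\det A(\cdot,y(\cdot)))$.
Let $\Phi_1$ be the map
\[
(x,y)\mapsto\Bigl(x,\ \frac{y_++y_-}{2}+\frac{y_+-y_-}{2}\,y\Bigr)
\]
near $\Sigma$, joined to the identity by a fixed cut-off.
The determinant of $A_1=\Phi_1^*A$ vanishes at $y=\pm1$, so it is divisible by $1-y^2$.
On $\Sigma$, the form $A_1$ is therefore a positive multiple of
\begin{equation}\label{E:Sym}
(\xi_y+b\,\xi_x)^2-(1-y^2)\,e^2\xi_x^2,
\end{equation}
where $b,e\in C^\infty(\Sigma)$ are smooth tame in $A$, and $(b,e)=(0,\omega)$ for $A=A_0$.

\emph{Step 2: the flow on the torus.}
Put $y=\sin t$ with $t\in\T$.
The two families of characteristics of \eqref{E:Sym} together form the orbits of the vector field $\partial_t+f\partial_x$ on $\T^2$, where
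\[
f(x,t)=b(x,\sin t)\cos t+e(x,\sin t)\cos^2t.
\]
Let $\Theta(t)=\int_0^t\cos^2t'\,dt'=t/2+(\sin2t)/4$.
For small $p\in C^\infty(\T^2)$ of mean zero and small $\lambda\in\R$, we set
\[
\xi=x-\omega\Theta(t)+p(x,t),\qquad\mathcal{N}(p,\lambda)=-\partial_t\xi/\partial_x\xi-\lambda.
\]
Then $\mathcal{N}(0,0)=\omega\cos^2t$.
The map $\Xi(x,t)=(\xi+\omega t/2,t)$ is a diffeomorphism of $\T^2$.
If we write $\dot p=\psi\circ\Xi$, the equation $D\mathcal{N}(\dot p,\dot\lambda)=\dot f$ becomes
\[
\Bigl(\partial_t+\frac\omega2\partial_x\Bigr)\psi=-\{\partial_x\xi\,(\dot f+\dot\lambda)\}\circ\Xi^{-1}.
\]
The right-hand side has mean zero exactly when $\int(\partial_x\xi)^2(\dot f+\dot\lambda)\,dx\,dt=0$, and this determines $\dot\lambda$.
By \eqref{E:Dio}, Fourier series then give $\psi$ with a fixed loss of derivatives.
The additive constant is fixed by $\int\dot p=0$.
The resulting family of inverses is smooth tame.

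By Theorem \ref{T:NM}(ii), every $f$ near $\omega\cos^2t$ equals $\mathcal{N}(p,\lambda)$ for a unique small $(p,\lambda)$, which is smooth tame in $f$.
This defines $p$ and $\lambda(A)$.

For the coefficient of $L_{r_\mu}$ we have $y_\pm=\pm(1+\mu_1/\delta^2)^{1/2}$, $b=0$ and $e=\omega+k\mu_1$.
Then $p=-k\mu_1(\sin2t)/4$ and $\lambda=-k\mu_1/2$, which proves (i).

\emph{Step 3: regularity up to the parabolic curves.}
From now on let $\lambda(A)=0$, so that
\begin{equation}\label{E:FI}
\partial_t\xi+f\partial_x\xi=0.
\end{equation}
We split $p$ into its even and odd parts under $t\mapsto\pi-t$.
By \eqref{E:FI}, $\partial_tp=0$ where $\cos t=0$, so the odd part vanishes there to third order.
Whitney's theorem on even functions \cite{Whi} gives
\[
p(x,t)=\chi(x,\sin t)+\cos^3t\;\zeta(x,\sin t),\qquad\chi,\zeta\in C^\infty(\Sigma).
\]
That theorem loses half of the $y$-derivatives, so we use the equation to show that $\chi$ and $\zeta$ are controlled.

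Let $\hat\zeta=(1-y^2)\zeta$.
The odd and even parts of \eqref{E:FI} in $\cos t$ are
\begin{align}
\partial_y\chi&=G_1:=-b(1+\partial_x\chi)-e(1-y^2)\partial_x\hat\zeta,\label{E:S1}\\
(1-y^2)\partial_y\zeta-3y\zeta&=G_2:=\omega-e-e\,\partial_x\chi-b\,\partial_x\hat\zeta.\label{E:S2}
\end{align}
Write $|\cdot|_{i,j}$ for the supremum on $\Sigma$ of all derivatives of order at most $i$ in $x$ and at most $j$ in $y$.
Equation \eqref{E:S2} says that $\partial_y\{(1-y^2)^{3/2}\zeta\}=(1-y^2)^{1/2}G_2$.
For $y\geq0$, integration from $y$ to $1$ gives
\[
\zeta(x,y)=-(1+y)^{-3/2}\int_0^1\tau^{1/2}(1+y_\tau)^{1/2}G_2(x,y_\tau)\,d\tau,\qquad y_\tau=1-\tau(1-y).
\]
A similar formula holds for $y\leq0$.
Hence
\begin{equation}\label{E:Fu}
|\zeta|_{i,j}\leq c_{i,j}|G_2|_{i,j}.
\end{equation}

Let $N_s=|A-A_0|_{s+l}$ with $l$ large, and restrict to $N_0\leq1$.
Then $N_iN_j\leq cN_{i+j}$ by \eqref{E:Int}, and
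\[
|b|_s+|e-\omega|_s+|p|_{s+3}\leq c_sN_s.
\]
We claim that
\begin{equation}\label{E:Ind}
|\chi|_{i,j}+|\hat\zeta|_{i,j}\leq c_{i,j}N_{i+j}\quad\text{for all }i,j.
\end{equation}
For $j=0$ this follows from the bound for $p$.
Suppose that it holds for some $j$ and all $i$.
The Leibniz rule gives $|G_1|_{i,j}+|G_2|_{i,j}\leq cN_{i+j+1}$, and \eqref{E:Fu} gives
\[
|\zeta|_{i,j}\leq cN_{i+j+1}.
\]
Since $\partial_y\chi=G_1$ and $\partial_y\hat\zeta=G_2+y\zeta$, we obtain \eqref{E:Ind} for $j+1$.
Thus $|\chi|_s+|\zeta|_s\leq c_sN_{s+1}$ for all $s$, and $\chi$ and $\zeta$ are controlled.

\emph{Step 4: the change of variables.}
Let $I(y)=\int_0^y(1-s^2)^{1/2}\,ds$.
For $|t|\leq\pi/2$ we have $\Theta(t)=I(\sin t)$ and $\Theta(\pi-t)=\pi/2-I(\sin t)$.
By \eqref{E:FI}, the differentials of
\[
\xi^\pm=x+\chi\mp\omega I(y)\pm(1-y^2)^{3/2}\zeta
\]
span the two null lines of \eqref{E:Sym} in the interior of $\Sigma$.
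For small $\upsilon$,
\[
I\bigl(y+(1-y^2)\upsilon\bigr)-I(y)=(1-y^2)^{3/2}\int_0^\upsilon\{1-2ys-(1-y^2)s^2\}^{1/2}\,ds.
\]
By the implicit function theorem, there is a smooth function $\Upsilon(y,\zeta)$, defined for $|y|\leq1$ and small $\zeta$, such that $\Upsilon(y,0)=0$ and the last integral equals $-\zeta/\omega$ for $\upsilon=\Upsilon(y,\zeta)$.
We define
\[
\Psi(x,y)=\bigl(x+\chi(x,y),\ y+(1-y^2)\Upsilon(y,\zeta(x,y))\bigr).
\]
This map is smooth on $\Sigma$, controlled, and preserves both boundary circles.
By construction,
\[
\xi^\pm=\{x\mp\omega I(y)\}\circ\Psi.
\]
We extend $\Psi-\mathrm{id}$ by Seeley's operator \cite{See}, which is bounded in every $C^s$, and cut it off.
This makes $\Psi$ a controlled diffeomorphism of $S^2$ close to the identity, with $\Psi(\Sigma)=\Sigma$.

Let $\Phi=\Phi_1\circ\Psi^{-1}$.
In the interior of $\Sigma$, the forms $\Phi^*A$ and $A_0$ have the same two distinct null lines, spanned by $d\{x\mp\omega I(y)\}$.
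They are therefore proportional there, and on all of $\Sigma$ by continuity.
With the cut-off $\vartheta$ of \eqref{E:Fam}, we set
\[
\sigma=\exp\Bigl(\frac\vartheta2\log\frac{(\Phi^*A)^{zz}}{A_0^{zz}}\Bigr),\qquad B=\sigma^{-2}\Phi^*A-A_0.
\]
Then $\Phi$, $\sigma$ and $B$ are smooth and controlled, and $B=0$ on $\Sigma$.
This proves (ii). \qed

\end{document}
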